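\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[T1]{fontenc}
\usepackage{parskip}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{question}{Question}

\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tC}{\widetilde{C}}
\newcommand{\tcC}{\widetilde{\mathcal{C}}}

\title[Complete curves in configuration spaces]{Complete curves in configuration spaces of a curve, and questions of Harris--Morrison and Takhtajan}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be a smooth complex projective curve of genus $\geq 2$. We show that, for every $n$, any two points of the space of $n$ distinct ordered points on $C$ are joined by a chain of complete curves. In particular this space contains complete curves, which answers a question of Harris and Morrison. It follows that its holomorphic functions are constant, which answers a question of Takhtajan. We also show that $M_{g,n}$ is connected by chains of complete curves for $g\geq 3$. The main step is to construct, from a torsion point of a Prym variety, a projective curve $T$ and a morphism $T\times C\to\PP^1$ that factors through neither projection.
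\end{abstract}
\maketitle

\section{Introduction}

All varieties in this paper are complex. For a smooth projective curve $C$ and a positive integer $n$, the configuration space
\[
\Conf_n(C)=\{(x_1,\dots,x_n)\in C^n \mid x_i\neq x_j \text{ for } i\neq j\}
\]
is the complement of the big diagonal in $C^n$. If $C$ has genus $g\geq 2$, its quotient by $\operatorname{Aut}(C)$ is the fibre of $M_{g,n}\to M_g$ over $[C]$.

Complete subvarieties of $M_g$ and $M_{g,n}$ have been studied since Kodaira's construction \cite{Kod}; see \cite{Diaz}, \cite{GH}, \cite{Zaal}, \cite{Choi} and the account in \cite[\S 2D]{HM}. The standard examples are families of covers of a fixed curve whose branch points move without colliding. This leads to the following question, discussed by Harris and Morrison in \cite[\S 2D]{HM}.

\begin{question}\label{q1}
Let $C$ be a smooth projective curve of genus $\geq 2$. Does $\Conf_n(C)$ contain a complete curve for every $n$?
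\end{question}

For $n=2$ the answer is yes, because the difference map from $C\times C$ to the Jacobian contracts the diagonal to a point. An approach to $n=3$ is attributed to Nori in \cite{HM}. If $C$ covers an elliptic curve, translations give complete curves for all $n$; compare \cite{GH}. In positive characteristic, Choi \cite{Choi} constructs complete subvarieties of $M_{g,n}$ from a semiampleness theorem of Keel, but that theorem fails in characteristic zero \cite{Keel}. To our knowledge, Question \ref{q1} was open for a general complex curve and every $n\geq 4$. We answer it for all $C$ and $n$, in a stronger form.

\begin{maintheorem}\label{A}
Let $C$ be a smooth projective curve of genus $\geq 2$, and $n\geq 1$ an integer. Then:
\begin{enumerate}
\item every point of $\Conf_n(C)$ lies on a complete curve in $\Conf_n(C)$;
\item any two points of $\Conf_n(C)$ are joined by a chain of complete curves in $\Conf_n(C)$.
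\end{enumerate}
\end{maintheorem}

The dimension cannot be improved. The fibres of a projection $\Conf_n(C)\to C$ are quasi-affine, so $\Conf_n(C)$ contains no complete surface.

We deduce Theorem \ref{A} from a statement about products of curves, whose precise version is Theorem \ref{pencil}.

\begin{maintheorem}\label{B}
For every smooth projective curve $C$ of genus $\geq 2$ there are a smooth projective curve $T$ and a morphism $F:T\times C\to\PP^1$ that factors through neither projection.
\end{maintheorem}

Here is an outline of the argument. Given such an $F$ and distinct $\lambda_1,\dots,\lambda_n\in\PP^1$, the solutions of $F(t,x_i)=\lambda_i$ move with $t$ and never collide. To find $F$, take an \'etale double cover $\tC\to C$ with involution $\sigma$, and send an effective divisor $D$ of degree $g$ on $\tC$ to the class of $D-\sigma D$. This Abel--Prym map has a source of dimension $g$ and an image of dimension $g-1$. The divisors $D$ that meet $\sigma D$ map to a subvariety of dimension only $g-2$. So a general fibre is a complete curve along which $D$ and $\sigma D$ stay disjoint. Over a torsion point, multiples of $D$ and $\sigma D$ span a pencil without base points, and this gives $F$.

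Our first application concerns the following question of Takhtajan.

\begin{question}\label{q2}
Let $C$ be a compact Riemann surface of genus $\geq 2$. Is every holomorphic function on $\Conf_n(C)$ constant?
\end{question}

Bansal, Sarkar and Vats \cite[Remark 4.3]{BSV} sketch a proof for regular algebraic functions, based on \cite{BKLV}, and record the holomorphic case as apparently open. Theorem \ref{A} settles it, with no growth condition along the diagonals.

\begin{maintheorem}\label{C}
Let $C$ be a compact Riemann surface of genus $\geq 2$. For every $n$, all holomorphic functions and all plurisubharmonic functions on $\Conf_n(C)$ are constant.
\end{maintheorem}

With divisors of degree $g-1$ in place of $g$, the same construction allows the curve to vary.

\begin{maintheorem}\label{D}
Let $g\geq 3$ and $n\geq 1$. Then:
\begin{enumerate}
\item for every smooth projective curve $C$ of genus $g$ and general $x\in\Conf_n(C)$, the point $[C,x]$ lies on a complete curve in $M_{g,n}$ whose image in $M_g$ is a curve;
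\item any two points of $M_{g,n}$ are joined by a chain of complete curves in $M_{g,n}$.
\end{enumerate}
\end{maintheorem}

After preliminaries in \S 3, Theorem \ref{B} is proved in \S 4, Theorems \ref{A} and \ref{C} in \S 5, and Theorem \ref{D} in \S 6.

\section{Notations and conventions}

\begin{itemize}
\item Varieties and curves are irreducible. A \textit{complete curve} in a variety $U$ is a one-dimensional subvariety of $U$ that is proper over $\mathbb{C}$. A \textit{chain} of complete curves is a connected finite union of them.
\item On a curve, \textit{almost all} means all but finitely many.
\item For a morphism $z:T\to C$, its graph is $\Gamma_z\subset T\times C$. For a morphism $F:T\times C\to\PP^1$, we write $F_t=F(t,\cdot)$.
\item $C$ denotes a smooth projective curve of genus $g\geq 2$. We fix a connected \'etale double cover $\pi:\tC\to C$ with covering involution $\sigma$. Thus $\tC$ has genus $2g-1$.
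\item $P\subset\operatorname{Pic}^0(\tC)$ is the kernel of $1+\sigma^*$, written additively. It is a projective algebraic group of dimension $g-1$, whose identity component $P^0$ is the Prym variety; see \cite{Mum}.
\item The \textit{Abel--Prym maps} $a:\tC\to P$ and $u_k:\tC^k\to P$ are given by
\[
a(y)=\OO_{\tC}(y-\sigma y),\qquad u_k(y_1,\dots,y_k)=a(y_1)+\dots+a(y_k).
\]
Note that $a(\sigma y)=-a(y)$. The image of $u_k$ is denoted by $V_k$ or $V_k(\tC)$, and $V_0=\{0\}$.
\end{itemize}

\section{Abel--Prym maps and disjoint divisors}

This section contains two lemmas. The first is standard. The second produces all the morphisms to $\PP^1$ that we use.

\begin{lemma}\label{dim}
For a closed subvariety $Y\subset P$ and $k\geq 0$, we have
\[
\dim(Y+V_k)=\min(\dim Y+k,\ g-1).
\]
In particular, $V_{g-1}$ and $V_g$ are connected components of $P$. Torsion points are Zariski dense in both.
\end{lemma}

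\begin{proof}
The translation-invariant $1$-forms on $P$ correspond to the holomorphic $1$-forms $\omega$ on $\tC$ with $\sigma^*\omega=-\omega$, and $a$ pulls back the form corresponding to $\omega$ to $2\omega$. So the images of the differentials $da_y$, for $y\in\tC$, span the Lie algebra of $P$.

Suppose $\dim Y<g-1$, and let $p$ be a smooth point of $Y$. Choose $y$ such that the image of $da_y$ is not contained in $T_pY$. The sum map $Y\times\tC\to P$ has rank $\dim Y+1$ at $(p,y)$, so $\dim(Y+V_1)=\dim Y+1$. The formula follows by induction on $k$.

Finally, let $q\in P$ and choose $e\geq 1$ with $eq\in P^0$. As $P^0$ is divisible, $eq=eq'$ for some $q'\in P^0$. So the component of $q$ is the translate of $P^0$ by the torsion point $q-q'$, and its torsion points are dense.
\end{proof}

\begin{lemma}\label{disjoint}
Let $\cC\to B$ be a smooth projective family of curves of genus $g$ over a smooth projective curve. Let $\pi:\tcC\to\cC$ be an \'etale double cover with involution $\sigma$, such that $p:\tcC\to B$ has connected fibres. Let $y_1,\dots,y_k$ be sections of $p$, with $k\geq 2$, and put
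\[
D=\sum_j y_j(B),\qquad \eta_b=u_k(y_1(b),\dots,y_k(b)).
\]
Suppose there is $m\geq 1$ such that $m\eta_b=0$ and $\eta_b\notin V_{k-2}(\tC_b)$ for all $b\in B$. Then there is a morphism $F:\cC\to\PP^1$ with
\[
F^*(\infty)=2m\,\pi_*D.
\]
\end{lemma}

\begin{proof}
First we show that $D$ and $\sigma D$ are disjoint. Otherwise $y_j(b)=\sigma y_l(b)$ for some $j,l,b$. Since $\sigma$ has no fixed point, $j\neq l$. Then the terms $a(y_j(b))$ and $a(y_l(b))$ of $\eta_b$ cancel, so $\eta_b\in V_{k-2}(\tC_b)$, a contradiction.

The line bundle $L=\OO_{\tcC}(m(D-\sigma D))$ is trivial on every fibre of $p$. So it is pulled back from $B$, and hence $\sigma^*L\cong L$. By its definition we also have $\sigma^*L\cong L^{-1}$. Thus $L^{\otimes 2}$ is trivial, and there is a rational function $f$ on $\tcC$ with
\[
\operatorname{div}(f)=2mD-2m\,\sigma D.
\]
Its zeros and poles are disjoint, so $f$ is a morphism $\tcC\to\PP^1$.

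The function $f\cdot\sigma^*f$ has no zeros or poles, so it is a nonzero constant. After scaling $f$ we may assume $\sigma^*f=1/f$. Then $f+1/f$ is a $\sigma$-invariant morphism $\tcC\to\PP^1$, with polar divisor $2m(D+\sigma D)=2m\,\pi^*\pi_*D$. It descends to the required $F$.
\end{proof}

\section{A third fibration on a product of curves}

We now prove Theorem \ref{B}, together with the control on $F$ needed in \S 5.

A \textit{moving pencil} on $C$ is a pair $(T,F)$, where $T$ is a smooth projective curve and $F:T\times C\to\PP^1$ is a morphism that is nonconstant on every $\{t\}\times C$ and on every $T\times\{x\}$. It is \textit{adapted} to a finite set $S\subset C$ if, for almost all $t\in T$, the map $F_t$ is injective on $S$ and unramified at each point of $S$.

Let $\eta\in V_g\setminus V_{g-2}$ be a torsion point, of order $m$ say. Such points are dense in $V_g$ by Lemma \ref{dim}. Since $\dim V_g=g-1$, every point of $u_g^{-1}(\eta)$ lies on a complete curve in $u_g^{-1}(\eta)$. Take any such curve, and let
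\[
y=(y_1,\dots,y_g):T\longrightarrow \tC^g
\]
be its normalization. Put $z_j=\pi\circ y_j:T\to C$. Lemma \ref{disjoint}, applied to the constant family $T\times C\to T$, gives a morphism $F:T\times C\to\PP^1$ with
\begin{equation}\label{poles}
F^*(\infty)=2m\sum_{j=1}^g\Gamma_{z_j}.
\end{equation}
At least one $z_j$ is nonconstant. So $F$ has degree $2mg>0$ on each $\{t\}\times C$, and degree $2m\sum_j\deg z_j>0$ on each $T\times\{x\}$. Thus $(T,F)$ is a moving pencil. We call it a \textit{Prym pencil over $\eta$}. This proves Theorem \ref{B}.

\begin{theorem}\label{pencil}
Let $S\subset C$ be finite. There is a closed subset $W_S\subsetneq V_g$ containing $V_{g-2}$, such that every Prym pencil over a torsion point of $V_g\setminus W_S$ is adapted to $S$. In particular, moving pencils adapted to $S$ exist.
\end{theorem}

\begin{proof}
Let
\[
W_S=V_{g-2}\ \cup\bigcup_{s,s'\in\pi^{-1}(S)}\bigl(a(s)+a(s')+V_{g-2}\bigr).
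\]
This is a closed subset of $V_g$ of dimension $g-2$. Let $(T,F)$ be a Prym pencil over $\eta\notin W_S$. Then for each $t\in T$ there is at most one index $j$ with $z_j(t)\in S$.

Fix $p\in S$. Choose $j$ with $z_j$ nonconstant, and $t_p\in T$ with $z_j(t_p)=p$. For $q\in S\setminus\{p\}$, equation \eqref{poles} gives
\[
F(t_p,p)=\infty\neq F(t_p,q).
\]
So $F(t,p)\neq F(t,q)$ for almost all $t$.

Near $(t_p,p)$, the polar divisor of $F$ is $2m\Gamma_{z_j}$. So $1/F=w^{2m}$ on an analytic neighbourhood of this point, where $w$ is a reduced local equation of $\Gamma_{z_j}$. Since $\Gamma_{z_j}$ is a graph, $\partial w/\partial x\neq 0$ near $(t_p,p)$, where $x$ is a local coordinate on $C$. Since $z_j$ is nonconstant, $w(t,p)\neq 0$ for $t\neq t_p$ close to $t_p$. For these $t$, the map $F_t$ is unramified at $p$. This is a Zariski open condition on $t$, so it holds for almost all $t$.
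\end{proof}

\section{Complete curves in configuration spaces}

Here we prove Theorems \ref{A} and \ref{C}. Given a moving pencil $(T,F)$ and $t\in T$, call $x\in\Conf_n(C)$ \textit{good for $F_t$} if the values $F_t(x_i)$ are pairwise distinct and $F_t$ is unramified at each $x_i$. This is a Zariski open condition on $x$.

\begin{lemma}\label{curve}
Let $(T,F)$ be a moving pencil, and let $x$ be good for $F_{t_0}$. Put
\[
Z_x=\{(t,z)\in T\times C^n\mid F(t,z_i)=F(t_0,x_i)\text{ for all } i\}.
\]
Then every irreducible component of $Z_x$ is a curve, and its image in $C^n$ is a complete curve in $\Conf_n(C)$.
\end{lemma}

\begin{proof}
The projective set $Z_x$ is locally cut out by $n$ equations in a variety of dimension $n+1$, so each component has dimension $\geq 1$. The projection $Z_x\to T$ is finite because each $F_t$ is nonconstant. The projection $Z_x\to C^n$ is finite because each $F(\cdot,z_1)$ is nonconstant. So each component is a curve and maps onto a complete curve in $C^n$. For $(t,z)\in Z_x$ the values $F(t,z_i)$ are pairwise distinct, and hence so are the $z_i$.
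\end{proof}

\begin{proof}[Proof of Theorem \ref{A}(1)]
Let $x\in\Conf_n(C)$. By Theorem \ref{pencil}, there is a moving pencil $(T,F)$ adapted to $\{x_1,\dots,x_n\}$. So $x$ is good for some $F_{t_0}$. Apply Lemma \ref{curve} to a component of $Z_x$ through $(t_0,x)$.
\end{proof}

For the second part we need the tangent directions of these curves. Let $(T,F)$ be a moving pencil, $t\in T$, and $\partial_t$ a nonzero tangent vector of $T$ at $t$. Define a rational vector field $v_t$ on $C$ by
\begin{equation}\label{field}
dF_{(t,p)}\bigl(\partial_t,\,v_t(p)\bigr)=0.
\end{equation}
It is regular at every point $p$ where $F_t$ is unramified. At such a point, $v_t(p)=0$ if and only if $F(\cdot,p)$ is ramified at $t$. If $x$ is good for $F_t$, we put
\[
v_t(x)=(v_t(x_1),\dots,v_t(x_n))\in T_x(C^n).
\]

\begin{theorem}\label{transverse}
Let $V\subsetneq\Conf_n(C)$ be a closed subvariety. There are a moving pencil $(T,F)$, a point $t\in T$, and a smooth point $x$ of $V$ that is good for $F_t$, such that $v_t(x)\notin T_xV$.
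\end{theorem}

\begin{proof}
Suppose not. Fix $x^0\in V$, and let $S_0\subset C$ be the set of its coordinates. If $(T,F)$ is adapted to $S_0$, then $x^0$ is good for $F_t$ for almost all $t$. As goodness is an open condition, we obtain:

\begin{itemize}
\item[$(*)$] If $(T,F)$ is adapted to $S_0$, then for almost all $t$ there is a dense open subset of $V$ on which $v_t(x)$ is defined and tangent to $V$.
\end{itemize}

We regard the coordinates $x_i$ as morphisms $V\to C$.

\underline{\textit{Claim 1:}} No $x_i$ is constant on $V$.

If $x_i$ were constant, $(*)$ would give $v_t(x_i^0)=0$ for almost all $t$, for any moving pencil adapted to $S_0$. Then $F(\cdot,x_i^0)$ would be constant, which is false. This proves Claim 1.

\underline{\textit{Claim 2:}} For $i\neq j$, the map $(x_i,x_j):V\to C\times C$ is dominant.

Suppose it is not. By Claim 1, the closure of its image is a curve $R$ that dominates both factors, and $R$ is not the diagonal. Let $p_1,p_2:R^\nu\to C$ be the projections from the normalization of $R$. Define
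\[
H=\{y\in\tC^g\mid (\pi y_k,\pi y_l)\in R\text{ for some } k,l\},
\]
where $k=l$ is allowed. This is a closed set of dimension $\leq g-1$.

We first show that $u_g(H)=V_g$. On a finite cover of $R^\nu$, the maps $p_1,p_2$ lift to maps $q_1,q_2$ with target $\tC$. Since $aq_1$ is nonconstant, the two maps
\[
aq_1+aq_2,\qquad aq_1+a\sigma q_2=aq_1-aq_2
\]
cannot both be constant. Replacing $q_2$ by $\sigma q_2$ if necessary, we may assume that the image of the first is a curve $Y\subset V_2$. Then $u_g(H)$ contains $Y+V_{g-2}$, which equals $V_g$ by Lemma \ref{dim}.

Since $\dim H\leq\dim V_g$, the set $H\cap u_g^{-1}(\eta)$ is finite and nonempty for general $\eta\in V_g$. Choose such an $\eta$ that is torsion and lies outside $W_{S_0}$. Let $(T,F)$ be a Prym pencil over $\eta$, constructed from a curve in $u_g^{-1}(\eta)$ that passes through a point of $H$. It is adapted to $S_0$. Consider
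\[
G:T\times R^\nu\longrightarrow\PP^1\times\PP^1,\qquad G(t,r)=\bigl(F(t,p_1(r)),\,F(t,p_2(r))\bigr).
\]
By \eqref{poles}, $G(t,r)=(\infty,\infty)$ if and only if $p_1(r)=z_k(t)$ and $p_2(r)=z_l(t)$ for some $k,l$. For a given $t$, there are finitely many such $r$, and there is at least one exactly when $y(t)\in H$. So $G^{-1}(\infty,\infty)$ is finite and nonempty. Hence $G$ is dominant, and $dG$ is invertible on a dense open set.

On the other hand, by $(*)$, for almost all $t$ the vector $\bigl(v_t(p_1(r)),v_t(p_2(r))\bigr)$ is tangent to $R$ for almost all $r$. Let $w$ be the corresponding tangent vector of $R^\nu$ at $r$. By \eqref{field}, $dG(\partial_t,w)=0$. So $dG$ is degenerate on a Zariski dense set. This contradiction proves Claim 2.

We now finish the proof of the theorem. Since $V$ has positive codimension, it has a nonzero rational conormal vector field. So there are a smooth dense open set $V^\circ\subset V$ and sections $\alpha_i$ of $x_i^*K_C$ over $V^\circ$, not all zero, such that
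\[
\sum_i\langle\alpha_i,\xi_i\rangle=0\qquad\text{for every tangent vector }(\xi_1,\dots,\xi_n)\text{ of }V^\circ.
\]
After renumbering and shrinking $V^\circ$, we may assume that $\alpha_1$ vanishes nowhere. By the two claims, we may also assume that $x_1:V^\circ\to C$ and all the maps $(x_1,x_j):V^\circ\to C\times C$, $j\geq 2$, are smooth.

Take a moving pencil adapted to the finite set
\[
S=S_0\cup\bigl(C\setminus x_1(V^\circ)\bigr).
\]
For almost all $t$, the vector field $v=v_t$ is nonzero, is regular on $S$, and satisfies the conclusion of $(*)$. Fix such a $t$. Then
\begin{equation}\label{relation}
\sum_i\langle\alpha_i,v(x_i)\rangle=0
\end{equation}
as a rational function on $V^\circ$.

Since $g\geq 2$, the nonzero vector field $v$ has a pole $p$. As $p\notin S$, the fibre of $x_1:V^\circ\to C$ over $p$ is nonempty. Each $x_j$ with $j\geq 2$ is smooth on this fibre, hence nonconstant on each of its components. So the fibre contains a point at which none of $x_2,\dots,x_n$ is a pole of $v$. At this point the first term of \eqref{relation} has a pole and all the other terms are regular, a contradiction.
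\end{proof}

\begin{proof}[Proof of Theorem \ref{A}(2)]
Being joined by a chain of complete curves is an equivalence relation on $\Conf_n(C)$. Any two dense open sets meet, so it suffices to show that every equivalence class $E$ contains a dense open set.

Let $A\subset E$ be a locally closed subvariety of the largest possible dimension, and let $V$ be its closure in $\Conf_n(C)$. Suppose $V\neq\Conf_n(C)$. Take $(T,F)$ and $t_0$ as in Theorem \ref{transverse}. The conditions on $x$ in that theorem are open in $V$. So, after shrinking $A$, we may assume that every $x\in A$ is a smooth point of $V$, is good for $F_{t_0}$, and has $v_{t_0}(x)\notin T_xA$. Put
\[
\cZ=\{(x,t,z)\in A\times T\times C^n\mid (t,z)\in Z_x\}.
\]
The projection $\cZ\to A$ is proper and has the section $s(x)=(x,t_0,x)$. By the implicit function theorem, $\cZ\to A\times T$ is \'etale along $s(A)$. So $s(A)$ lies in a unique irreducible component $\cZ_0$ of $\cZ$.

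Let $\cZ_0\to A'\to A$ be the Stein factorization. Then $A'$ is irreducible and finite over $A$, and $s$ induces a section of $A'\to A$. So $A'\to A$ is bijective, and all fibres of $\cZ_0\to A$ are connected. The fibre over $x$ is a closed connected subset of $Z_x$ containing $(t_0,x)$. By Lemma \ref{curve}, the image of the map
\[
e:\cZ_0\longrightarrow\Conf_n(C),\qquad e(x,t,z)=z,
\]
is therefore contained in $E$.

At the smooth point $s(x)$ of $\cZ_0$, the image of $de$ contains $T_xA$, and by \eqref{field} it also contains $v_{t_0}(x)$. So the constructible set $e(\cZ_0)\subset E$ has dimension greater than $\dim A$. This contradicts the choice of $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $h$ be holomorphic or plurisubharmonic on $\Conf_n(C)$. By the maximum principle, its pullback to the normalization of any complete curve is constant, where the constant $-\infty$ is allowed in the plurisubharmonic case. So $h$ is constant along every chain of complete curves. Theorem \ref{A}(2) now shows that $h$ is constant.
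\end{proof}

\begin{remark}
The assumption $g\geq 2$ is needed once $n\geq 2$. The space $\Conf_n(\PP^1)$ is affine. On an elliptic curve, translations give a complete curve through every configuration, but $\wp(x_1-x_2)$ is a nonconstant holomorphic function. So Theorems \ref{A}(2) and \ref{C} fail in genus $1$.
\end{remark}

\section{Complete curves in moduli spaces of pointed curves}

Theorem \ref{D} will follow from Theorem \ref{A} and the next result.

\begin{theorem}\label{kodaira}
Let $C$ be a smooth projective curve of genus $g\geq 3$. There is a dense open set $U_C\subset M_g$ with the following property. For every $[C']\in U_C$, there are a smooth projective family $\cC\to B$ over a smooth projective curve, having $C$ and $C'$ as fibres, and a morphism $F:\cC\to\PP^1$ that is nonconstant on every fibre of $\cC\to B$.
\end{theorem}

\begin{proof}
By Lemma \ref{dim}, we can choose a nonzero torsion point $\eta\in V_{g-1}\setminus V_{g-3}$. Fix $m\geq 3$ with $m\eta=0$.

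Consider connected \'etale double covers of smooth curves of genus $g$, together with a full level $m$ structure on the covering curve. These objects have no nontrivial automorphisms. They have a smooth fine moduli space, each connected component of which is finite and surjective over $M_g$. Choose a level structure on $\tC$, let $b_0$ be the corresponding point, and let $N$ be the component containing it. Write $\tC_b\to C_b$ for the cover corresponding to $b\in N$.

The level structure extends $\eta$ to a section $b\mapsto\eta_b\in\operatorname{Pic}^0(\tC_b)[m]$. This section is everywhere nonzero and everywhere killed by $1+\sigma^*$. The groups $\ker(1+\sigma^*)$ form a topologically locally trivial family over $N$. The sets $V_{g-1}(\tC_b)$ are connected components of these groups, and they vary continuously with $b$. Since $N$ is connected, it follows that
\begin{equation}\label{member}
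\eta_b\in V_{g-1}(\tC_b)\qquad\text{for all } b\in N.
\end{equation}
Let
\[
N'=\{b\in N\mid\eta_b\in V_{g-3}(\tC_b)\}.
\]
This is a closed subset of $N$ that does not contain $b_0$.

\underline{\textit{Claim:}} $\dim N'\leq 3g-5$.

Let $b\in N'$. Cancelling pairs of conjugate points, we can write $\eta_b=\OO(D-\sigma D)$, where $D$ is effective of degree $k\leq g-3$ and disjoint from $\sigma D$. As $\eta_b\neq 0$, we have $k\geq 1$. Choose a function $f$ on $\tC_b$ with divisor $m(D-\sigma D)$, scaled so that $\sigma^*f=1/f$. Then $f+1/f$ descends to a map $h:C_b\to\PP^1$ of degree $mk$.

The form $df/f$ has at most $2k$ poles, all simple, so it has at most $4g-4+2k$ zeros. These zeros are permuted freely by $\sigma$, so $f+1/f$ takes at most $2g-2+k\leq 3g-5$ values on them. Every other branch value of $h$ belongs to $\{2,-2,\infty\}$.

Thus $C_b$ is a cover of $\PP^1$ of degree at most $m(g-3)$, branched only over three fixed points and at most $3g-5$ further points. By Riemann's existence theorem, such covers are parametrized by finitely many Hurwitz spaces of dimension at most $3g-5$. As $N\to M_g$ is finite, the Claim follows.

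For $g\geq 3$, the closure of $M_g$ in the Satake compactification of $A_g$ is a projective variety in which the complement of $M_g$ has codimension $\geq 2$; see \cite[\S 2C]{HM}. Let $\overline N$ be the normalization of this variety in the function field of $N$. Then $N$ is the preimage of $M_g$ in $\overline N$. By the Claim, the complement of $N\setminus N'$ in $\overline N$ has codimension $\geq 2$.

Let $U_C\subset M_g$ be the complement of $[C]$ and of the image of $N'$. Given $[C']\in U_C$, choose $b_1\in N$ above it. Blow up $\overline N$ at $b_0$ and $b_1$, and take a general complete intersection curve of very ample divisors. This curve is irreducible, meets both exceptional divisors, and avoids any given closed set of codimension $\geq 2$. So its image is a complete curve $B_0\subset N\setminus N'$ through $b_0$ and $b_1$.

By \eqref{member}, the projective set
\[
\{(b,y)\mid b\in B_0,\ y\in\tC_b^{\,g-1},\ u_{g-1}(y)=\eta_b\}
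\]
surjects onto $B_0$. Let $B$ be the normalization of a complete curve in it that dominates $B_0$. The pullback $\tcC\to\cC\to B$ of the universal double cover comes with $g-1$ sections of $\tcC\to B$. They satisfy the assumptions of Lemma \ref{disjoint} with $k=g-1$. We obtain a morphism $F:\cC\to\PP^1$ of degree $2m(g-1)>0$ on every fibre of $\cC\to B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Let $[C']\in U_C$ with $C'\not\cong C$, and take $\cC\to B$ and $F$ as in Theorem \ref{kodaira}. For general $x\in\Conf_n(C)$, the values $F(x_i)$ are pairwise distinct. Consider
\[
Z=\{(z_1,\dots,z_n)\in\cC\times_B\dots\times_B\cC\mid F(z_i)=F(x_i)\text{ for all } i\}.
\]
As in Lemma \ref{curve}, every component of $Z$ has dimension $\geq 1$ and is finite over $B$, hence surjects onto $B$. The coordinates of each point of $Z$ are pairwise distinct. So a component through $x$ maps onto a complete curve in $M_{g,n}$, which passes through $[C,x]$ and meets the fibre of $M_{g,n}\to M_g$ over $[C']$. This proves (1).

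For (2), take two points of $M_{g,n}$, lying over $[C_1]$ and $[C_2]$. Choose $[C']\in U_{C_1}\cap U_{C_2}$ different from both. By the previous paragraph, for $i=1,2$ there is a complete curve in $M_{g,n}$ meeting the fibres over $[C_i]$ and $[C']$. By Theorem \ref{A}(2), any two points in the same fibre are joined by a chain of complete curves. Putting these curves and chains together joins the two given points.
\end{proof}

\end{document}
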